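\documentclass{amsart}
\usepackage[a4paper,centering,textwidth=145mm,textheight=195mm]{geometry}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calN}{\mathcal{N}}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{thm}{Theorem}
\newtheorem*{question}{Question}
\newtheorem*{corol*}{Corollary}

\theoremstyle{remark}
\newtheorem*{remk}{Remark}

\title[Pythagoras numbers of rational function fields]{A linear bound
  for the Pythagoras number\\ of a rational function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the Pythagoras number of a rational function field in terms of
the Pythagoras number of its field of constants: if every sum of squares
in a field $k$ is a sum of $p$ squares, then every sum of squares in
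$k(t)$, or in a finite extension of $k$ of any degree, is a sum of
$6p+2$ squares. Finiteness of the Pythagoras number is therefore
inherited by all finitely generated extensions. The proof is elementary
and requires no hypothesis on the orderings or the cohomological
dimension of~$k$.
\end{abstract}

\maketitle

In 1906, Landau~\cite{La} proved that every sum of squares in $\Q(t)$ is
a sum of eight squares,\footnote{The optimal number is five, by
Pourchet~\cite{Po}.} thus extending to rational functions the uniformity
found in Lagrange's four-square theorem. The least integer $p$ such that
every sum of squares in a field $k$ is a sum of $p$ squares is the
\emph{Pythagoras number} $p(k)$; it is infinite if there is no such
integer. Every positive integer occurs as a Pythagoras number, as
Hoffmann~\cite{Ho} has shown. Whether Landau's theorem reflects a
general phenomenon is a long-standing problem, for which we refer to the
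books of Pfister~\cite[Ch.~7]{Pf} and Lam~\cite[XI.5 and XIII.6]{Lam}:

\begin{question}
  Let $k$ be a field such that $p(k)$ is finite. Is $p\bigl(k(t)\bigr)$
  finite? Can it be bounded in terms of $p(k)$ alone?
\end{question}

The classical approach, which goes back to Landau and was put in general
form by Pfister, reduces the question to algebraic extensions. For $k$
real, $p\bigl(k(t)\bigr)$ is finite if and only if the levels $s(L)$ of
the nonreal finite extensions $L$ of $k$ are bounded. The general
estimate available for this purpose is Pfister's inequality
$p(L)\leq[L:k]\,p(k)$, which grows with the degree.

Uniform bounds have been obtained under additional hypotheses on $k$.
Pfister~\cite{Pf67} treated function fields over real closed fields.
Fields of finite virtual cohomological dimension can be handled through
the Milnor conjecture, as in the work of Colliot-Th\'el\`ene and
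Jannsen~\cite{CTJ}. Becker~\cite{Be78} proved that a real field $k$
satisfies $p\bigl(k(t)\bigr)=2$ if and only if all its real finite
extensions are pythagorean, and Becher--Grimm--Van Geel~\cite{BGV}
settled the behavior of the problem over complete discretely valued
fields. As far as we know, the question has remained open even when
$p(k)=1$. We answer it for all fields:

\begin{thm}
  Let $k$ be a field with finite Pythagoras number $p$, and let $N$ be
  the least power of~$2$ such that $N\geq3p+2$, so that $N\leq6p+2$.
  Then:
  \begin{enumerate}
  \item[(a)] $s(L)\leq3p+1$ for every nonreal finite extension $L$ of
    $k$;
  \item[(b)] $p\bigl(k(t)\bigr)\leq N$;
  \item[(c)] $p(L)\leq N$ for every finite extension $L$ of $k$.
  \end{enumerate}
\end{thm}

Linear growth cannot be improved, since $p\bigl(k(t)\bigr)\geq p+1$ for
$k$ real by a theorem of Cassels~\cite{Ca}. We do not claim that the
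constants are optimal.

The proof bears some resemblance to the proof by
Qu\'eguiner-Mathieu and Tignol~\cite{QT} of the Artin--Springer theorem
in Schur index~$2$, which builds on an argument of Rost~\cite{Ro}. They
express values of a quadratic form as norms $z\,\iota(z)$ of Laurent
polynomials, and they shorten an isotropic vector by exchanging part of
it for a vector of lower degree on which the form takes the same value.
We also build isotropic vectors, for sums of squares over $L$, out of
polynomial norms $z\,\iota(z)$, and we shorten them by exchanging a
vector for one with the same value and fewer coordinates. The quantity
that decreases is now the number of norms involved, and the function
field of a conic, which is the setting of~\cite{QT}, is not needed.

More precisely, near each real place of $k$ we find a monic polynomial
over $k$ that is a norm from $L(\sqrt{-1})[t]$ and has a negative
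constant term. By compactness, finitely many of them serve all the real
places, and $r$ such polynomials produce an isotropic vector with $2r+p$
entries. At first $r$ depends on $L$. The reduction step shows that $r$
can be lowered as long as $r>p+1$. It rests on two observations:
polynomials that serve disjoint closed sets of places can be merged into
one, and a bound on $p(k)$ limits the dimension of the space of places.

Several ingredients are classical. The real holomorphy ring and its
representation by continuous functions come from the work of
Dubois~\cite{Du} and Becker~\cite{Be82}. Taking norms from the field
fixed by a complex conjugation is a familiar device in real
approximation for tori, and the fact that these norms are sums of two
squares in $L$ is an instance of Knebusch's norm principle~\cite{Kn}.
The regrouping of a covering into families of disjoint sets is borrowed
from dimension theory, see Ostrand~\cite{Os}.

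The first section collects what we need on sums of squares and real
places. The norm polynomials are constructed in \S\,\ref{sec:norm}, and
\S\,\ref{sec:proof} contains the reduction step and the proof of the
theorem. Iterating the theorem yields:

\begin{corol*}
  If $p(k)\leq2^n$ with $n\geq1$, then $p(F)\leq2^{n+2d+2}$ for every
  finitely generated extension $F$ of $k$ of transcendence degree~$d$.
  If $p(k)\leq2$, and in particular if $k$ is pythagorean, then
  $p\bigl(k(t)\bigr)\leq8$ and every nonreal finite extension of $k$ has
  level at most~$4$.
\end{corol*}

\subsection*{Notation}
A field is \emph{real} if $-1$ is not a sum of squares in it. The
\emph{level} $s(F)$ of a nonreal field $F$ is the least $s$ such that
$-1$ is a sum of $s$ squares in $F$. We use two theorems of Pfister
(see~\cite[Ch.~X and~XI]{Lam}): the nonzero sums of $2^n$ squares in a
field form a multiplicative group, and the level is a power of~$2$. For
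$x$, $y\in F^n$ we write $x\cdot y=\sum_jx_jy_j$.

\section{Sums of squares and real places}
\label{sec:real}

Apart from the lemma in \S\,\ref{subsec:unit}, this section is a review
of known material. Throughout, $k$ is a real field.

Let $v$ be a valuation with real residue field on a field $F$. If $x_1$,
\ldots, $x_n\in F$ are not all zero, then dividing by an $x_j$ of least
value shows that
\begin{equation}
  \label{eq:val}
  x_1^2+\cdots+x_n^2\neq0
  \qquad\text{and}\qquad
  v(x_1^2+\cdots+x_n^2)=2\min_jv(x_j).
\end{equation}
In particular, $F$ is real. Note also that every nonreal field $F$
satisfies
\begin{equation}
  \label{eq:nonreal}
  s(F)\leq p(F)\leq s(F)+1,
\end{equation}
because $4x=(x+1)^2-(x-1)^2$, and because sums of squares are squares in
characteristic~$2$.

\subsection{Reduction to levels}
\label{subsec:levels}

The following result is due to Pfister, see~\cite[XI.5]{Lam}. We include
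its proof, which is a degree reduction in the literal sense.

\begin{prop}
  \label{prop:pfister}
  Let $N$ be a power of~$2$ such that $p(k)\leq N$ and $s(L)<N$ for
  every nonreal finite extension $L$ of $k$. Then
  $p\bigl(k(t)\bigr)\leq N$, and $p(L)\leq N$ for every finite extension
  $L$ of $k$.
\end{prop}

\begin{proof}
  Let $G$ be the group of nonzero sums of $N$ squares in $k(t)$. Suppose
  some nonzero sum of squares in $k(t)$ lies outside $G$. Multiplying by
  a square, we may take it to be a polynomial $f$, and we choose $f$ of
  least degree. Then $f$ is square-free. It is not constant:
  by~\eqref{eq:val} for the $t$-adic valuation, a constant that is a sum
  of squares in $k(t)$ is a sum of squares in $k$, and $p(k)\leq N$.

  Let $g$ be an irreducible factor of $f$. The $g$-adic value of $f$ is
  odd, so $k[t]/(g)$ is nonreal by~\eqref{eq:val}. Its level is less
  than $N$, hence there are polynomials $u_1$, \ldots, $u_N$ of degree
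  less than $\deg g$, not all zero, such that
  \[
    u_1^2+\cdots+u_N^2=gh\qquad\text{for some $h\in k[t]$.}
  \]
  Since $k$ is real, $h\neq0$, and $\deg h<\deg g$. The polynomial
  $fh/g=f\cdot gh\cdot g^{-2}$ is a sum of squares of smaller degree
  than $f$, so it lies in $G$. As $gh\in G$, we get $f\in G$, a
  contradiction. Thus $p\bigl(k(t)\bigr)\leq N$.

  Let $L$ be a finite extension of $k$. If $L$ is nonreal, then
  $p(L)\leq N$ by~\eqref{eq:nonreal}. If $L$ is real, write
  $L=k[t]/(g)$. A sum of squares in $L$ lifts to a sum of squares in
  $k[t]$, which is a sum of $N$ squares of rational functions.
  By~\eqref{eq:val} these functions have no pole at $g$, so the relation
  can be reduced modulo~$g$.
\end{proof}

\subsection{The real holomorphy ring}
\label{subsec:holo}

Let $X$ be the set of orderings of $k$. It is compact for the topology
generated by the sets $\{P\mid x>_P0\}$, $x\in k$,
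see~\cite[VIII.6]{Lam}. For $P\in X$, the elements of $k$ that lie
between two integers for the ordering $P$ form a valuation ring
$\calO_P$, and
\[
  \lambda_P\colon\calO_P\to\R,\qquad
  \lambda_P(x)=\sup\{q\in\Q\mid q<_Px\}
\]
is a ring homomorphism whose kernel is the maximal ideal. The \emph{real
holomorphy ring} of $k$ is
\[
  H=\bigcap_{P\in X}\calO_P.
\]
It contains $\Q$, and for $x_1$, \ldots, $x_n\in k$ it contains the
elements
\begin{equation}
  \label{eq:bounded}
  c=(1+x_1^2+\cdots+x_n^2)^{-1}
  \qquad\text{and}\qquad cx_1,\ \ldots,\ cx_n.
\end{equation}
The \emph{space of real places} of $k$ is the set $M$ of homomorphisms
$H\to\R$ obtained by restricting some $\lambda_P$, with the topology of
pointwise convergence. Each $x\in H$ defines a continuous function
\[
  \widehat x\colon M\to\R,\qquad \widehat x(\xi)=\xi(x).
\]

\begin{prop}
  \label{prop:M}
  (a) The space $M$ is compact and Hausdorff.\\
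  (b) Every continuous function $M\to\R$ is a uniform limit of functions
  $\widehat x$ with $x\in H$.\\
  (c) If $x\in H$ and $\widehat x>0$ on $M$, then $x$ is a nonzero sum
  of squares in $k$.
\end{prop}

\begin{proof}
  (a) For $x\in H$ and $\alpha\in\R$, the set
  $\{P\mid\lambda_P(x)>\alpha\}$ is the union of the open sets
  $\{P\mid x>_Pq\}$ over the rationals $q>\alpha$. Applying this to
  $\pm x$, we see that $P\mapsto\lambda_P(x)$ is continuous. Hence $M$
  is a continuous image of $X$ in the Hausdorff space $\R^H$.

  (b) The functions $\widehat x$ form a $\Q$-algebra that contains~$1$
  and separates points, so the Stone--Weierstrass theorem applies to its
  closure.

  (c) The element $x$ is positive for every ordering, hence it is a sum
  of squares by Artin's theorem~\cite[VIII.1]{Lam}.
\end{proof}

\subsection{Unit vectors}
\label{subsec:unit}

The next lemma is the exchange on which the reduction step of
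\S\,\ref{sec:proof} depends.

\begin{lemma}
  \label{lem:unit}
  Let $n>p(k)$. For every $x\in k^n$ there exists $w\in H^n$ such that
  $w\cdot w=1$ and $w\cdot x=0$.
\end{lemma}

\begin{proof}
  Since $x\cdot x$ is a sum of $n-1$ squares, there is a vector
  $y\in k^n$ with last coordinate~$0$ such that $y\cdot y=x\cdot x$. Let
  $\tau$ be the identity if $x=y$. Otherwise $x-y$ is anisotropic
  because $k$ is real, and we let $\tau$ be the reflection along $x-y$.
  In both cases $\tau$ is an isometry and $\tau(y)=x$. Let
  $e=(0,\ldots,0,1)$ and $w=\tau(e)$. Then $w\cdot w=1$ and
  $w\cdot x=e\cdot y=0$. The first equation shows that the coordinates
  of $w$ lie between $-1$ and $1$ for every ordering, so $w\in H^n$.
\end{proof}

\section{Norm polynomials and negative systems}
\label{sec:norm}

In this section $k$ is a real field and $L$ is a nonreal finite
extension of $k$ in which $-1$ is not a square. Let $K=L(i)$ with
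$i^2=-1$, and let $\iota$ be the nontrivial $L$-automorphism of $K$,
extended to $K[t]$ by $\iota(t)=t$. We call \emph{norm polynomials} the
elements of
\[
  \calN=\{m\in H[t]\mid \text{$m$ is monic and $m=z\,\iota(z)$ for some
    $z\in K[t]$}\}.
\]
The set $\calN$ contains~$1$. It is closed under products and under the
substitutions $t\mapsto t+b$ with $b\in H$. For $m\in\calN$, the element
$m(0)\in H$ is a sum of two squares in $L$. For $\xi\in M$, we write
$\xi(m)\in\R[t]$ for the polynomial obtained by applying $\xi$ to the
coefficients of $m$.

\begin{prop}
  \label{prop:local}
  For every $\xi\in M$ there exists $m\in\calN$ such that
  $\xi\bigl(m(0)\bigr)<0$.
\end{prop}

\begin{proof}
  Choose an ordering $P$ that induces $\xi$, and write $\calO=\calO_P$
  and $\lambda=\lambda_P$. Let $E$ be a finite Galois extension of $k$
  containing $K$, with Galois group $\Gamma$, and let $B$ be the
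  integral closure of $\calO$ in $E$. Then $B$ is stable under $\Gamma$
  and $B\cap k=\calO$. Since $B$ is integral over $\calO$, the map
  $\lambda$ extends to a ring homomorphism $\pi\colon B\to\C$. Let
  $\overline\pi$ be its complex conjugate.

  For $x\in B$, the polynomial $\prod_{\gamma\in\Gamma}(t-\gamma x)$
  lies in $\calO[t]$. Its image under $\lambda$ has the roots
  $\pi(\gamma x)$, and $\overline\pi(x)$ is one of them. Thus $B$ is the
  union of the kernels of the maps $\overline\pi-\pi\circ\gamma$. A
  $\Q$-vector space is not a finite union of proper subspaces, hence
  \[
    \overline\pi=\pi\circ\gamma_0\qquad\text{for some
      $\gamma_0\in\Gamma$.}
  \]
  The set
  \[
    D=\{\gamma\in\Gamma\mid \pi\circ\gamma=\pi\text{ or }
    \pi\circ\gamma=\overline\pi\}
  \]
  is closed under products, so it is a subgroup of $\Gamma$, and it
  contains $\gamma_0$.
  \medbreak

  \noindent\textit{Step 1: if $\gamma\in D$ and $\gamma(i)=-i$, then the
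    fixed field $E^\gamma$ is real.}
  We have $i\in B$ and $\pi(\gamma i)=-\pi(i)\neq\pi(i)$, hence
  $\pi\circ\gamma=\overline\pi$. Therefore $\pi$ takes real values on
  $B'=B\cap E^\gamma$, which is the integral closure of $\calO$ in
  $E^\gamma$. The kernel of $\pi$ on $B'$ lies over the maximal ideal of
  $\calO$, so it is a maximal ideal. The localizations of the integral
  closure of a valuation ring at its maximal ideals are valuation rings,
  see~\cite[\S\,3.2]{EP}. We thus obtain a valuation on $E^\gamma$ whose
  residue field embeds in $\R$, and $E^\gamma$ is real
  by~\eqref{eq:val}.
  \medbreak

  \noindent\textit{Step 2: for every $\theta\in E^D$, the polynomial}
  \[
    m_\theta=\prod_{\gamma D\in\Gamma/D}(t-\gamma\theta)\in k[t]
  \]
  \textit{has the form $z\,\iota(z)$ with $z\in K[t]$.}
  Let $\Lambda=\Gal(E/L)$ and $\Lambda_0=\Gal(E/K)$, a subgroup of
  index~$2$. Suppose $\rho\in\Lambda$ fixes a coset $\gamma D$. Then
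  $\gamma^{-1}\rho\gamma$ lies in $D$, and its fixed field contains the
  nonreal field $\gamma^{-1}(L)$. By Step~1 it fixes $i$. Hence $\rho$
  fixes $\gamma(i)=\pm i$, which means that $\rho\in\Lambda_0$. It
  follows that each orbit of $\Lambda$ on $\Gamma/D$ consists of two
  orbits of $\Lambda_0$, which are interchanged by the elements of
  $\Lambda\setminus\Lambda_0$. Select one of the two in each case, and
  let $S\subset\Gamma/D$ be the union of the selected orbits. Then
  $z=\prod_{\gamma D\in S}(t-\gamma\theta)$ lies in $K[t]$, and
  $\iota(z)$ is the corresponding product over the complement of $S$.
  \medbreak

  \noindent\textit{Step 3: there exists $\theta\in B\cap E^D$ such that
    $\lambda(m_\theta)\in\R[t]$ has a simple real root.}
  Using again that $B$ is not a finite union of proper $\Q$-subspaces,
  choose $\eta\in B$ on which distinct homomorphisms of the form
  $\pi\circ\gamma$ take distinct values. For $\gamma\in\Gamma$, let
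  \[
    f_\gamma=\prod_{\delta\in D}\bigl(t-\pi(\gamma\delta\eta)\bigr)
    \in\C[t].
  \]
  The only roots of $f_1$ are $\pi(\eta)$ and
  $\overline\pi(\eta)=\pi(\gamma_0\eta)$. If $\gamma\notin D$, the root
  $\pi(\gamma\eta)$ of $f_\gamma$ differs from both, so
  $f_\gamma\neq f_1$. Choose an integer $n$ such that
  $f_\gamma(n)\neq f_1(n)$ for all $\gamma\notin D$, and set
  \[
    \theta=\prod_{\delta\in D}(n-\delta\eta)\in B\cap E^D.
  \]
  Then $m_\theta\in\calO[t]$ and $\pi(\gamma\theta)=f_\gamma(n)$, hence
  $\pi(\theta)$ is a simple root of $\lambda(m_\theta)$. This root is
  real, because $\overline\pi(\theta)=\pi(\gamma_0\theta)=\pi(\theta)$.
  \medbreak

  It remains to adjust $\theta$. Write
  $m_\theta=t^d+x_1t^{d-1}+\cdots+x_d$ and let
  $c=(1+x_1^2+\cdots+x_d^2)^{-1}$. Then $\lambda(c)>0$, and
  \[
    m_{c\theta}=t^d+cx_1t^{d-1}+\cdots+c^dx_d
  \]
  lies in $H[t]$ by~\eqref{eq:bounded}, hence in $\calN$ by Step~2. The
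  real polynomial $\xi(m_{c\theta})$ has the simple real root
  $\lambda(c)\pi(\theta)$, so it is negative at some $q\in\Q$. The
  polynomial $m=m_{c\theta}(t+q)$ has the required property.
\end{proof}

Call a closed subset $Z\subset M$ \emph{negative} if there exists
$m\in\calN$ such that $\xi\bigl(m(0)\bigr)<0$ for all $\xi\in Z$. The
empty set is negative. The following property is the reason for keeping
track of whole polynomials, although only their constant terms enter the
definition.

\begin{prop}
  \label{prop:union}
  A finite union of pairwise disjoint negative sets is negative.
\end{prop}

\begin{proof}
  By induction, it suffices to treat two disjoint negative sets $Z_1$
  and $Z_2$, with corresponding polynomials $m_1$, $m_2\in\calN$. These
  polynomials are monic, and their coefficients define bounded functions
  on $M$. Hence there is a real number $R$ such that
  \[
    \xi(m_j)(u)>0\qquad\text{for $j=1$, $2$, all $\xi\in M$ and all
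      $u\geq R$.}
  \]
  Since $Z_1$ and $Z_2$ are compact, there is also $\delta>0$ such that
  \[
    \xi(m_j)(u)<0\qquad\text{for $j=1$, $2$, all $\xi\in Z_j$ and all
      $u\in[-\delta,\delta]$.}
  \]
  Urysohn's lemma and Proposition~\ref{prop:M}(b) provide $b_1$,
  $b_2\in H$ such that
  \[
    \lvert\widehat b_1\rvert\leq\delta\text{ and }\widehat b_2\geq R
    \text{ on $Z_1$,}
    \qquad
    \lvert\widehat b_2\rvert\leq\delta\text{ and }\widehat b_1\geq R
    \text{ on $Z_2$.}
  \]
  The polynomial $m=m_1(t+b_1)\,m_2(t+b_2)$ lies in $\calN$, and
  $m(0)=m_1(b_1)\,m_2(b_2)$. At each point of $Z_1\cup Z_2$, one of
  these two factors is negative and the other is positive.
\end{proof}

A \emph{negative system of size $r$} is a sequence $(m_1,\ldots,m_r)$ of
norm polynomials such that for every $\xi\in M$ at least one of the
numbers $\xi\bigl(m_j(0)\bigr)$ is negative. Negative systems exist, by
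Proposition~\ref{prop:local} and the compactness of $M$. To such a
system we attach the continuous functions
\begin{equation}
  \label{eq:phi}
  \varphi_j\colon M\to\R,\qquad
  \varphi_j(\xi)=\max\bigl\{-\xi\bigl(m_j(0)\bigr),\,0\bigr\}
  \qquad\text{for $j=1$, \ldots, $r$.}
\end{equation}
They have no common zero, and every closed set on which some fixed
$\varphi_j$ is positive is a negative set. The size of a system controls
the length of an isotropic vector:

\begin{lemma}
  \label{lem:iso}
  If $p=p(k)$ is finite and there is a negative system of size $r$, then
  $s(L)\leq2r+p-1$.
\end{lemma}

\begin{proof}
  Let $a_j=m_j(0)$. On the compact space $M$ we have
  \[
    \sum_{j=1}^r\varphi_j^2\,\widehat a_j=-\sum_{j=1}^r\varphi_j^3<0.
  \]
  If $g_1$, \ldots, $g_r\in H$ approximate $\varphi_1$, \ldots,
  $\varphi_r$ closely enough, the element $a=\sum_jg_j^2a_j\in H$
  therefore satisfies $\widehat a<0$ on $M$. By
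  Proposition~\ref{prop:M}(c), $-a$ is a nonzero sum of $p$ squares in
  $k$. On the other hand, $a$ is a sum of $2r$ squares in $L$, since
  each $a_j$ is a sum of two. Adding these two expressions, we write $0$
  as a sum of $2r+p$ squares in $L$, not all zero.
\end{proof}

\section{Proof of the theorem}
\label{sec:proof}

We keep the notation of \S\,\ref{sec:norm} and assume that $p=p(k)$ is
finite. The main step is Lemma~\ref{lem:key}, which shortens every
negative system of size greater than $p+1$. We first translate
Lemma~\ref{lem:unit} into a statement about continuous functions.

\begin{lemma}
  \label{lem:perturb}
  Let $n>p$, let $\alpha_1$, \ldots, $\alpha_n$ be continuous real
  functions on $M$, and let $\varepsilon>0$. There exist continuous
  functions $\beta_1$, \ldots, $\beta_n$ on $M$, without common zero,
  such that $\lvert\beta_j-\alpha_j\rvert<\varepsilon$ for all $j$.
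\end{lemma}

\begin{proof}
  By Proposition~\ref{prop:M}(b), there is $x\in H^n$ such that
  $\lvert\widehat x_j-\alpha_j\rvert<\varepsilon/2$ for all $j$. Take
  $w\in H^n$ as in Lemma~\ref{lem:unit} and let
  $\beta_j=\widehat x_j+\frac\varepsilon2\,\widehat w_j$. From
  $w\cdot w=1$ we get $\lvert\widehat w_j\rvert\leq1$, hence
  $\lvert\beta_j-\alpha_j\rvert<\varepsilon$. Since moreover
  $w\cdot x=0$,
  \[
    \sum_{j=1}^n\beta_j^2=\sum_{j=1}^n\widehat x_j^{\,2}
    +\frac{\varepsilon^2}{4}>0.
    \qedhere
  \]
\end{proof}

\begin{remk}
  In the language of dimension theory, the lemma says that the covering
  dimension of $M$ is at most $p(k)$. No result from that theory is used
  below.
\end{remk}

\begin{lemma}
  \label{lem:key}
  If there is a negative system of size $r\geq p+2$, then there is a
  negative system of size $r-1$.
\end{lemma}

\begin{proof}
  Let $\varphi_1$, \ldots, $\varphi_r$ be the functions~\eqref{eq:phi}
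  attached to the given system. By compactness, there is
  $\varepsilon>0$ such that $\max_j\varphi_j\geq2\varepsilon$ on $M$.
  Since $r-1>p$, Lemma~\ref{lem:perturb} applies to the differences
  $\varphi_j-\varphi_r$ for $j<r$. It yields functions $\beta_1$,
  \ldots, $\beta_{r-1}$, and we put
  \[
    \psi_j=\beta_j+\varphi_r\quad\text{for $j<r$,}
    \qquad\qquad \psi_r=\varphi_r.
  \]
  Then $\lvert\psi_j-\varphi_j\rvert<\varepsilon$ for all $j$, and there
  is no point of $M$ at which $\psi_1$, \ldots, $\psi_r$ are all equal.
  Let
  \[
    \chi_j=\max\{\psi_j-\varepsilon,\,0\}\qquad\text{for $j=1$, \ldots,
      $r$.}
  \]
  These functions have the following properties:
  \begin{enumerate}
  \item[(i)] wherever $\chi_j$ is positive, $\varphi_j$ is positive;
  \item[(ii)] there is no point of $M$ at which $\chi_1$, \ldots,
    $\chi_r$ are all equal.
  \end{enumerate}
  Property~(i) follows from $\psi_j<\varphi_j+\varepsilon$. To
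  see~(ii), note that at any given point some $\varphi_j$ is at least
  $2\varepsilon$, so some $\chi_j$ is positive. If the $\chi_j$ were all
  equal at that point, they would all be positive, and the $\psi_j$
  would be equal as well.

  By~(ii) and compactness, there is $\delta>0$ such that
  \begin{equation}
    \label{eq:gap}
    \max_j\chi_j-\min_j\chi_j\geq(r-1)\,\delta\qquad\text{on $M$.}
  \end{equation}
  For each nonempty proper subset $S\subset\{1,\ldots,r\}$, consider the
  closed set
  \[
    Y_S=\{\xi\in M\mid \chi_j(\xi)\geq\chi_l(\xi)+\delta
    \text{ for all $j\in S$ and all $l\notin S$}\}.
  \]
  Fix $j\in S$. On $Y_S$ we have $\chi_j\geq\delta$, hence
  $\varphi_j>0$ by~(i). Thus $Y_S$ is negative.

  Suppose $S$ and $S'$ are distinct subsets of the same cardinality, and
  pick $j\in S\setminus S'$ and $l\in S'\setminus S$. Then
  $\chi_j>\chi_l$ on $Y_S$ and $\chi_l>\chi_j$ on $Y_{S'}$, so $Y_S$ and
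  $Y_{S'}$ are disjoint. Proposition~\ref{prop:union} now shows that the
  $r-1$ sets
  \[
    Z_n=\bigcup_{\lvert S\rvert=n}Y_S,\qquad n=1,\ \ldots,\ r-1,
  \]
  are negative.

  Finally, these sets cover $M$. Given $\xi\in M$, arrange the numbers
  $\chi_1(\xi)$, \ldots, $\chi_r(\xi)$ in decreasing order.
  By~\eqref{eq:gap}, two consecutive terms, say the $n$-th and the
  $(n+1)$-st, differ by at least $\delta$. If $S$ is the set of indices
  of the first $n$ terms, then $\xi\in Y_S\subset Z_n$. Choosing for
  each $Z_n$ a norm polynomial whose constant term is negative on $Z_n$,
  we obtain a negative system of size $r-1$.
\end{proof}

\begin{proof}[Proof of the theorem]
  Suppose first that $k$ is nonreal. By~\eqref{eq:nonreal}, every
  extension $F$ of $k$ satisfies $s(F)\leq s(k)\leq p$ and
  $p(F)\leq p+1$, and all three statements follow.

  Now let $k$ be real, and let $L$ be a nonreal finite extension of $k$.
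  If $-1$ is a square in $L$, then $s(L)=1$. Otherwise the results of
  \S\,\ref{sec:norm} apply. Take a negative system of minimal size $r$.
  Lemma~\ref{lem:key} shows that $r\leq p+1$, and Lemma~\ref{lem:iso}
  gives
  \[
    s(L)\leq2(p+1)+p-1=3p+1.
  \]
  This proves~(a). Since $N\geq3p+2$, the hypotheses of
  Proposition~\ref{prop:pfister} are satisfied, and (b) and (c) follow.
\end{proof}

\begin{proof}[Proof of the corollary]
  If $p(k)\leq2^n$ with $n\geq1$, then $3p(k)+2\leq2^{n+2}$, so the
  integer $N$ of the theorem is at most $2^{n+2}$. Applying~(b) $d$
  times yields $p\bigl(k(t_1,\ldots,t_d)\bigr)\leq2^{n+2d}$. The field
  $F$ is a finite extension of a copy of $k(t_1,\ldots,t_d)$, so
  $p(F)\leq2^{n+2d+2}$ by~(c). If $p(k)\leq2$, then $N=8$. Moreover,
  (a) gives $s(L)\leq7$, hence $s(L)\leq4$ because the level is a power
  of~$2$.
\end{proof}

\begin{remk}
  If $k$ is real and $M$ is finite, Propositions~\ref{prop:local}
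  and~\ref{prop:union} yield a negative system of size~$1$, so that
  $s(L)\leq p+1$. For example, $p\bigl(k(t)\bigr)\leq4$ for every
  pythagorean field with finitely many orderings. We do not know whether
  the bound~$8$ of the corollary can be replaced by~$4$ for all
  pythagorean fields.
\end{remk}

\end{document}
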